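\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[A quasilinear inverse source problem with local data]{A quasilinear inverse source problem with unknown nonlinearity and local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
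\maketitle

\section*{Abstract}
We consider $\nabla\cdot(\gamma(x,u)\nabla u)=F$ in a bounded smooth domain of $\R^n$, $n\ge2$. Both $\gamma$ and $F$ are unknown, and the measurements are made on an arbitrary open part of the boundary. We find the exact gauge of this problem. For $\gamma=\sigma+qu$, the data determine $(\sigma,q,F)$ up to a common constant factor if and only if $\sigma\nabla q-q\nabla\sigma$ vanishes identically on no open set. Liimatainen and Jaiswal had proved uniqueness from full data, with $q$ known and with $q$ and $\nabla(\sigma/q)$ nowhere zero.

The main step is a uniqueness theorem for the convection--diffusion equation with data on an arbitrary boundary patch in dimensions $n\ge3$. We obtain it from a maximum principle in the complex frequencies of exponentially growing solutions.

\section{Introduction}

Throughout, $\Omega\subset\R^n$, $n\ge2$, is bounded, open and connected with smooth boundary, and $\Gamma\subset\p\Omega$ is nonempty and open. We study
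\begin{equation}\label{eq:main}
\begin{cases}
\nabla\cdot(\gamma(x,u)\nabla u)=F&\text{in }\Omega,\\
u=u_0+f&\text{on }\p\Omega.
\end{cases}
\end{equation}
Call a triple of real functions $(\gamma,F,u_0)$ \emph{admissible} if $\gamma\in C^\infty(\overline\Omega\times\R)$, $F,u_0\in C^\infty(\overline\Omega)$, the function $u_0$ solves the equation, and $\gamma(x,u_0(x))>0$ on $\overline\Omega$. Fix $\alpha\in(0,1)$ and let
\[
\N_\delta=\{f\in C_c^\infty(\Gamma;\R):\|f\|_{C^{2,\alpha}(\p\Omega)}<\delta\}.
\]
For small $\delta$ and $f\in\N_\delta$, problem \eqref{eq:main} has a unique solution $u_f$ near $u_0$ (Theorem \ref{thm:wp}). The local Dirichlet-to-Neumann (DN) map is $\Lambda f=\p_\nu u_f|_\Gamma$. Two admissible triples \emph{have the same data} if $u_0=\tilde u_0$ on $\Gamma$ and $\Lambda=\wt\Lambda$ on $\N_\delta$ for some $\delta>0$. The boundary values of $u_0$ outside $\Gamma$ are not assumed known.

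\begin{itemize}
\item\textbf{Inverse source problem:} Which admissible triples have the same data?
\end{itemize}

\begin{remark}\label{rem:obstructions}
Replacing $(\gamma,F)$ by $(c\gamma,cF)$, with a constant $c>0$, does not change the solutions. For $\gamma=\sigma+qu$ there is another simple obstruction. If $\phi\in C_c^\infty(\Omega)$ and $q\nabla\phi=0$, then $u_f+\phi$ solves the equation with coefficients
\[
\tilde\sigma=\sigma-q\phi,\qquad \tilde q=q,\qquad \wt F=F+\nabla\cdot(\sigma\nabla\phi).
\]
So if $q$ vanishes on a spherical shell but not inside it, even $\sigma$ is not determined.
\end{remark}

Liimatainen and Jaiswal \cite{LJ} proved that $\sigma$ and $F$ are determined when $\Gamma=\p\Omega$, $\Omega$ is simply connected, $q$ is known, and $q$ and $\nabla(\sigma/q)$ have no zeros. They left the case of unknown $q$ open. Our first theorem removes or weakens each of these hypotheses, and its uniqueness criterion is necessary as well as sufficient.

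\begin{theorem}\label{thm:affine}
Let $(\sigma+qu,F,u_0)$ and $(\tilde\sigma+\tilde qu,\wt F,\tilde u_0)$ be admissible triples with the same data, and put
\[
W=\sigma\nabla q-q\nabla\sigma.
\]
There is a constant $c>0$ such that:
\begin{enumerate}
\item[(a)] $\tilde q=cq$ in $\Omega$, and $\wt F=cF$ on $\supp W$;
\item[(b)] if $\{q\ne0\}$ is dense in $\Omega$, then $\tilde\sigma=c\sigma$ in $\Omega$;
\item[(c)] if $\{W\neq0\}$ is dense in $\Omega$, then $(\tilde\sigma,\tilde q,\wt F)=c(\sigma,q,F)$ in $\Omega$.
\end{enumerate}
Conversely, if $W=0$ on a ball $B\Subset\Omega$, there is an admissible triple with the same $\sigma$, $q$ and data for which $\wt F-F$ is nonzero and supported in $B$.
\end{theorem}

Theorem \ref{thm:affine} follows from a description of the gauge for arbitrary $\gamma=\gamma(x,t)$. The data involve $\gamma$ only on the closure of the set reached by the solutions,
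\[
\U_\delta=\{(x,u_f(x)):x\in\Omega\cup\Gamma,\ f\in\N_\delta\}.
\]
This set is open in $(\Omega\cup\Gamma)\times\R$ by Lemma \ref{lem:open}.

\begin{theorem}\label{thm:gauge}
Two admissible triples have the same data if and only if there are $c,\delta>0$, a vector field $E\in C^\infty(\overline\Omega;\R^n)$, and a smooth function $\Phi(x,t)$ on a neighborhood of the graph of $u_0$ in $\overline\Omega\times\R$ containing $\U_\delta$, such that
\begin{align}
&\tilde u_0=\Phi(x,u_0),\qquad \wt F=cF+\nabla\cdot E&&\text{in }\Omega,\label{eq:g1}\\
&\tilde\gamma(x,\Phi)\,\p_t\Phi=c\gamma(x,t),\qquad \tilde\gamma(x,\Phi)\,\nabla_x\Phi=E(x)&&\text{on }\U_\delta,\label{eq:g2}\\
&\Phi(x,t)=t,\qquad E(x)=0&&\text{on }\U_\delta\cap(\Gamma\times\R).\label{eq:g3}
\end{align}
\end{theorem}

\begin{corollary}\label{cor:break}
Let two admissible triples have the same data. Suppose that for a dense set of $x\in\Omega$ the vectors $(\nabla_x\p_t^j\log\gamma)(x,u_0(x))$, $j\ge1$, span a space of dimension at least two. Then $\wt F=cF$. If in addition $\gamma$ and $\tilde\gamma$ are real-analytic in $t$, then $\tilde\gamma=c\gamma$.
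\end{corollary}

These results rest on a linear theorem, which to our knowledge is new for $n\ge3$. Write $P_X=\Delta+X\cdot\nabla$.

\begin{theorem}\label{thm:linear}
Let $X_1,X_2\in C^\infty(\overline\Omega;\R^n)$. Suppose that for every $h\in C_c^\infty(\Gamma)$ the solutions of $P_{X_j}z_j=0$, $z_j|_{\p\Omega}=h$, satisfy $\p_\nu z_1=\p_\nu z_2$ on $\Gamma$. Then $X_1=X_2$ in $\Omega$.
\end{theorem}

\begin{remark}
$\bullet$ Where $q\neq0$ we have $W=-q^2\nabla(\sigma/q)$, and $c=1$ if $q=\tilde q\ne0$ at one point. Thus Theorem \ref{thm:affine} contains the theorem of \cite{LJ}. The sign condition $\nabla\cdot(q\nabla u_0)\le0$ used there is not needed.

$\bullet$ If the flux $a_f\p_\nu u_f|_\Gamma$ is measured instead, where $a_f=\gamma(x,u_f)$, all results hold with $c=1$. Indeed, the linearized flux map has principal symbol $a_f|\xi'|$, so it determines $a_f|_\Gamma$ and hence $\Lambda$.

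$\bullet$ Analyticity cannot be dropped in Corollary \ref{cor:break}. In Theorem \ref{thm:gauge} one may take $E=0$ and let $\Phi=\Phi(t)$ be any increasing diffeomorphism of $\R$ equal to the identity near $u_0(\p\Omega)$.

$\bullet$ Conductivities depending on $\nabla u$ are not treated here. Their linearizations are anisotropic, and our proof needs a Euclidean principal part.
\end{remark}

\subsection{Earlier works}
Linearization of a nonlinear DN map goes back to Isakov \cite{Is}, and Sun \cite{Su} used it to recover $\gamma(x,u)$ when $F=0$. Partial data results for quasilinear conductivities with $F=0$ include \cite{KKU,WZ}. Liimatainen and Lin \cite{LL} discovered that a nonlinearity can break the gauge of an inverse source problem; see also \cite{KLL,LLW}. Johansson, Nurminen and Salo \cite{JNS} determined a general semilinear term up to gauge near a given solution. Like \cite{Su,JNS}, we use first linearizations at a whole family of solutions.

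Theorem \ref{thm:linear} is due to Imanuvilov, Uhlmann and Yamamoto \cite{IUY} when $n=2$. For $n\geq3$ it is known with full data \cite{NSU,CNS}, and for certain large subsets of the boundary \cite{DKSU07,KS}. The linearized Schr\"odinger problem on an arbitrary patch was solved in \cite{DKSU09}. From that paper we take the use of a Kelvin transform to create a convex point, and the idea of spreading exponential decay by a Phragm\'en--Lindel\"of argument. For recent work in dimension three, see \cite{UW}.

The preprints \cite{O1,O2} announce that one patch determines a smooth metric, a scalar conductivity, and a unitary connection. These are self-adjoint problems, and the conductivity result gives Theorem \ref{thm:linear} for gradient fields. The fields arising from \eqref{eq:main} are generally not gradients: for $\gamma=\sigma+qu$ their curl is $\gamma^{-2}\nabla u\wedge W$. Our passage from local to global uniqueness, through matching Green operators and a touching ball, follows the same outline as \cite{O1}. The local argument is different, and no result of \cite{O1,O2} is used.

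\subsection{Method of proof}
Multiplying a linearized solution by $\gamma(x,u_f)$ turns the linearized equation into the transpose of $P_{X_f}$, where $X_f=(\nabla_x\log\gamma)(x,u_f)$. Theorem \ref{thm:linear} determines $X_f$ for each $f$. Integration in $f$ shows that the Kirchhoff transforms of $u_f$ and $\tilde u_f$ agree, and this produces $\Phi$.

For Theorem \ref{thm:linear} we pair the difference of the two operators with Faddeev solutions of frequencies $\zeta_1,\zeta_2$, where $\re(\zeta_1+\zeta_2)=se_n$. The data show that this pairing is $O(e^{-cs})$ when both $\re\zeta_j$ lie near the segment $[0,se_n]$. To recover coefficients we need such a bound with $|\zeta_j|$ exponentially large in $s$. The pairing is not holomorphic, but its $\bar\p$-derivative involves only frequencies with the same real parts. It therefore obeys a maximum principle for barriers that depend only on the real parts. A suitable barrier extends the decay to all frequencies with only a polynomial loss.

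\section{Preliminaries}

Transposes refer to the bilinear pairing $\int uv$, and the dot product on $\C^n$ is bilinear. Thus $P_X^tw=\Delta w-\nabla\cdot(Xw)$ and
\begin{equation}\label{eq:green}
\int_\Omega(wP_Xz-zP_X^tw)=\int_{\p\Omega}\big(w\p_\nu z-z(\p_\nu w-X\cdot\nu\,w)\big).
\end{equation}
By the maximum principle and the Fredholm alternative, the Dirichlet problems for $P_X$ and $P_X^t$ are uniquely solvable \cite{GT}.

For $P=\Delta+X\cdot\nabla+V$ with bounded coefficients we use unique continuation and its standard quantitative form \cite{LR,LRL}. If $O$ is bounded, open and connected, $O_0\subset O$ is nonempty and open, and $O_1\Subset O$, then for $w\in H^2(O)$
\begin{equation}\label{eq:smallness}
\|w\|_{L^2(O_1)}\le C\|w\|_{H^1(O)}^{1-\vartheta}\big(\|Pw\|_{L^2(O)}+\|w\|_{L^2(O_0)}\big)^{\vartheta}.
\end{equation}
Here $C$ and $\vartheta\in(0,1)$ depend only on the sets and on bounds for $X$ and $V$.

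\begin{theorem}[Well-posedness]\label{thm:wp}
Let $(\gamma,F,u_0)$ be admissible. For small $f\in C^{2,\alpha}(\p\Omega)$, problem \eqref{eq:main} has a unique solution $u_f$ in a fixed neighborhood of $u_0$ in $C^{2,\alpha}(\overline\Omega)$. The map $f\mapsto u_f$ is smooth, and $u_f\in C^\infty(\overline\Omega)$ when $f$ is smooth.
\end{theorem}

\begin{proof}
Put $a=\gamma(x,u)$ and $X=(\nabla_x\log\gamma)(x,u)$. Since $\nabla a=aX+\p_t\gamma\,\nabla u$, the derivative of $u\mapsto\nabla\cdot(\gamma(x,u)\nabla u)$ is
\begin{equation}\label{eq:lin}
v\mapsto\nabla\cdot\big(a\nabla v+\p_t\gamma(x,u)\,v\nabla u\big)=P_X^t(av).
\end{equation}
At $u=u_0$ this operator and the trace define an isomorphism from $C^{2,\alpha}(\overline\Omega)$ onto $C^{\alpha}(\overline\Omega)\times C^{2,\alpha}(\p\Omega)$. The implicit function theorem and Schauder regularity give the claims.
\end{proof}

We always take $\delta$ so small that $\U_\delta$ lies in a strip $|t-u_0(x)|<\delta_0$ on which $\gamma>0$.

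\section{Linearization}

For $f\in\N_\delta$ and $h\in C_c^\infty(\Gamma)$ let
\[
a_f=\gamma(x,u_f),\quad X_f=(\nabla_x\log\gamma)(x,u_f),\quad v=\p_\epsilon u_{f+\epsilon h}|_{\epsilon=0},\quad w=a_fv.
\]
By \eqref{eq:lin},
\begin{equation}\label{eq:w}
P^t_{X_f}w=0\ \text{ in }\Omega,\qquad w=a_fh\ \text{ on }\p\Omega.
\end{equation}
In terms of $v$ the equation is $\Delta v+Z_f\cdot\nabla v+V_fv=0$, with $V_f$ smooth and
\begin{equation}\label{eq:Z}
Z_f=X_f+2(\p_t\log\gamma)(x,u_f)\nabla u_f.
\end{equation}
If two triples have the same data, then $\p_\nu v=\p_\nu\tilde v$ on $\Gamma$.

\begin{lemma}\label{lem:open}
If $h\ge0$ and $h\not\equiv0$, then $w>0$ in $\Omega$. The set $\U_\delta$ is open in $(\Omega\cup\Gamma)\times\R$, and its fibers over $x$ are intervals.
\end{lemma}

\begin{proof}
Let $P_{X_f}z=\phi\ge0$ with $z|_{\p\Omega}=0$. Then $z\le0$, so $\p_\nu z\ge0$, and \eqref{eq:green} gives $\int\phi w\ge0$. Hence $w\ge0$, and $w>0$ by the strong maximum principle. For each $x\in\Omega\cup\Gamma$ we can therefore choose $h$ with $v(x)>0$, which proves openness. The fibers are continuous images of the convex set $\N_\delta$.
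\end{proof}

\section{Boundary determination}

\begin{lemma}\label{lem:jets}
Let $\Delta+Z_j\cdot\nabla+V_j$, $j=1,2$, have smooth coefficients, uniquely solvable Dirichlet problems, and the same DN map $h\mapsto\p_\nu v|_\Gamma$ on $C_c^\infty(\Gamma)$. Then $Z_1=Z_2$ on $\Gamma$. If $V_1=V_2$, then $Z_1-Z_2$ vanishes to infinite order on $\Gamma$.
\end{lemma}

\begin{proof}
We use the factorization of \cite{LU,NSU}. In boundary normal coordinates $(x',r)$ write $\Delta=\p_r^2+\kappa\p_r+\Delta_r$ and $Z_j=(Z_j',Z_j^r)$. Modulo smoothing operators, the DN map is $-B_j(0)$, where $B_j(r)$ is a classical tangential pseudodifferential operator with principal symbol $-|\xi'|$ and
\[
\p_rB_j+B_j^2+(\kappa+Z_j^r)B_j+\Delta_r+Z_j'\cdot\nabla'+V_j\equiv0.
\]
Put $Z=Z_1-Z_2$. The operator $\beta=B_1-B_2$ has order zero and satisfies
\[
\p_r\beta+B_1\beta+\beta B_2+(\kappa+Z_1^r)\beta\equiv-\big(Z^rB_2+Z'\cdot\nabla'+V_1-V_2\big).
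\]
Its homogeneous symbols $\beta_0,\beta_{-1},\dots$ vanish over $\Gamma$. The terms of degree one give
\[
2|\xi'|\beta_0=e:=-Z^r|\xi'|+iZ'\cdot\xi'.
\]
Evaluating at $\pm\xi'$ shows that $Z=0$ on $\Gamma$.

Now let $V_1=V_2$ and $Z=O(r^k)$. For $j\ge1$, the terms of degree $1-j$ express $2|\xi'|\beta_{-j}-\p_r\beta_{1-j}$ linearly through $(x',\xi')$-derivatives of $\beta_0,\dots,\beta_{1-j}$, up to a term $O(r^k)$. By induction,
\[
\beta_{-j}=(2|\xi'|)^{-j-1}\p_r^je+O(r^{k-j+1}),\qquad 0\le j\le k.
\]
Taking $j=k$ and $r=0$ gives $\p_r^kZ=0$ on $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:bdry}
Let two triples have the same data, and let $\Gamma_0$ be a component of $\Gamma$. Then $\tilde\gamma/\gamma$ is constant on $\U_\delta\cap(\Gamma_0\times\R)$. For each $f\in\N_\delta$, the operators $P_{X_f}$ and $P_{\wt X_f}$ have the same DN map on $\Gamma_0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:jets} gives $Z_f=\wt Z_f$ on $\Gamma$. With $l=\log(\tilde\gamma/\gamma)$, the tangential part of \eqref{eq:Z} yields
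\[
\nabla'_xl(x,t)+2\p_tl(x,t)\nabla'(u_0+f)(x)=0\qquad\text{at }t=u_0(x)+f(x).
\]
We may vary $\nabla'f(x)$ while keeping $f(x)$ fixed. Hence $\p_tl=0$ and $\nabla'_xl=0$, which proves the first claim. After rescaling $(\tilde\gamma,\wt F)$, which does not affect $\wt X_f$, we may assume $l=0$ over $\Gamma_0$.

Let $h,h'\in C_c^\infty(\Gamma_0)$, and let $P_{X_f}z=0$ with $z|_{\p\Omega}=h'$. By \eqref{eq:green} and \eqref{eq:w},
\[
\int_{\Gamma_0}a_fh\,\p_\nu z=\int_{\Gamma_0}h'\big(a_f\p_\nu v+\p_t\gamma(x,u_f)\,h\,\p_\nu u_f\big).
\]
The right side and $a_f|_{\Gamma_0}$ are the same for both triples. So $\p_\nu z=\p_\nu\tilde z$ on $\Gamma_0$.
\end{proof}

\section{Solution to the linearized problem}

For $n=2$, Theorem \ref{thm:linear} is the corollary on convection terms in \cite[Section 1]{IUY}, applied on an arc compactly contained in $\Gamma$. In this section $n\ge3$.

Let $P_j=\Delta+X_j\cdot\nabla+V_j$ have smooth coefficients on an open set $U$. A \emph{Green operator} for $P_j$ is a linear map $G_j:C_c^\infty(U)\to C^\infty(U)$ such that $P_jG_j=G_jP_j=I$ on $C_c^\infty(U)$ and $G_j:L^2_{\rm comp}\to H^1_{\rm loc}$ is continuous. We require the same of $G_j^t$ and $P_j^t$. The pairs $(P_j,G_j)$ \emph{match} on an open set $O\subset U$ if $P_1=P_2$ on $O$ and $G_1f=G_2f$ on $O$ for all $f\in C_c^\infty(O)$. The transposed pairs then match too.

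\begin{proposition}\label{prop:local}
Let $K$ be a closed ball and $p\in\p K\cap U$. If $(P_1,G_1)$ and $(P_2,G_2)$ match on $U\setminus K$, then $X_1-X_2$ is curl free near $p$. If also $X_1=X_2$ on $U$, then $V_1=V_2$ near $p$.
\end{proposition}

\subsection{CGO solutions and a first estimate}
Let $\V=\{\zeta\in\C^n\setminus\{0\}:\zeta\cdot\zeta=0\}$. For $\zeta\in\V$ and $v\in\C^n$ put
\[
\ell(\zeta,v)=|\zeta|^{-1}\inf_{\lambda\in\C}\big(|\lambda|+|v-\lambda\zeta|\big).
\]
We write $(\zeta\cdot\nabla)^{-1}$ for the Cauchy transform in the planes parallel to $\re\zeta$ and $\operatorname{Im}\zeta$, and $B_r$ for the ball of radius $r$ about $0$. Dots denote derivatives in a complex parameter $\tau$. The next lemma collects properties of Faddeev's complex geometric optics (CGO) solutions \cite{Fa}. Part (c) is the $\bar\p$-equation of \cite{BC,NA,HN}. A proof is given in Appendix A.

\begin{lemma}\label{lem:cgo}
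Let $X,V\in C_c^\infty(B_3)$ be sufficiently small in $C^{2n+4}$. For $\zeta\in\V$ with $|\zeta|>1/2$ there are solutions $\psi=e^{\zeta\cdot x}m(x,\zeta)$ of $(\Delta+X\cdot\nabla+V)\psi=0$, smooth in $(x,\zeta)$, such that:
\begin{enumerate}
\item[(a)] $|m|+|\nabla_xm|\le C$;
\item[(b)] $m=\exp\big(-\frac12(\zeta\cdot\nabla)^{-1}(\zeta\cdot X)\big)+O(|\zeta|^{-1/2})$;
\item[(c)] along any holomorphic curve $\zeta(\tau)$,
\[
\bar\p_\tau\psi(x,\zeta)=\int\psi(x,\zeta+i\xi)\,d\mu_\tau(\xi),\qquad\|\mu_\tau\|\le C\ell(\zeta,\dot\zeta),
\]
where the measure $\mu_\tau$ is independent of $x$ and supported in $\{\xi\in\R^n:\zeta+i\xi\in\V\}$.
\end{enumerate}
The constants depend only on $n$ and on bounds for finitely many derivatives of $X$ and $V$.
\end{lemma}

After a large dilation about $p$, we may assume that $U$ contains the closed ball of radius $5$ about $p$, and that $X_j,V_j$ are as small as we wish in $C^{2n+5}$ there. Let $R$ be the radius of $K$. Take any $p'\in\p K$ with $|p'-p|<1$, and use orthonormal coordinates with origin $p'$ in which
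\begin{equation}\label{eq:K}
K=\{x_n\le-|x|^2/(2R)\}.
\end{equation}
All constants below are independent of $p'$.

Fix $\chi_0\in C_c^\infty(B_3)$ with $\chi_0=1$ on $B_2$, and set $\hat P_j=\Delta+\chi_0(P_j-\Delta)$. Let $\psi_1(\cdot,\zeta_1)$ and $\psi_2(\cdot,\zeta_2)$ be the CGO solutions for $\hat P_1$ and $\hat P_2^t$. The coefficients of $D=P_1-P_2$ are supported in $K$. Define
\[
H(\zeta_1,\zeta_2)=\int\chi_0\,\psi_2\,D\psi_1\,dx.
\]
Write $\omega_j=\re\zeta_j$, so that $|\zeta_j|=\sqrt2|\omega_j|$. We work on
\[
\M=\{(\zeta_1,\zeta_2)\in\V^2:\omega_1+\omega_2=se_n\text{ for some }s>0\},
\]
with the notation
\[
k=\zeta_1+\zeta_2,\quad Y=\zeta_1-\zeta_2,\quad y=\re Y,\quad\rho=|y|,\quad r=\rho/s.
\]
The equations $\zeta_j\cdot\zeta_j=0$ say that $Y\cdot k=0$ and $Y\cdot Y=-k\cdot k$. Also $|\zeta_1|+|\zeta_2|\le\sqrt2(s+\rho)$. Let
\[
\M_1=\M\cap\{s\geq 1,\ |\zeta_1|\geq 1,\ |\zeta_2|\ge1\},\qquad
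\G_\epsilon=\M\cap\{\dist(\omega_1,[0,se_n])\le\epsilon s\}.
\]
Outside $\G_\epsilon$ we have $|\omega_j|>\epsilon s$ and $r>2\epsilon$.

Since $|e^{k\cdot x}|\le1$ on $K$, Lemma \ref{lem:cgo}(a) gives
\begin{equation}\label{eq:H1}
|H|\le C(s+\rho)\quad\text{on }\M_1.
\end{equation}
Let $H^*$ be the supremum of $|H|$ over all pairs in $\V^2$ with given real parts $\omega_1,\omega_2$. By Lemma \ref{lem:cgo}(c), along holomorphic curves in $\M_1$,
\begin{equation}\label{eq:H2}
|\bar\p_\tau H|\le C\big(\ell(\zeta_1,\dot\zeta_1)+\ell(\zeta_2,\dot\zeta_2)\big)H^*.
\end{equation}
The equality of the Green operators enters only through the following estimate.

\begin{lemma}\label{lem:good}
There are $\epsilon,c\in(0,1)$ such that $|H|\le Ce^{-cs}$ on $\M_1\cap\G_\epsilon$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline B_1$, and put $J=\int\chi\psi_2D(\chi\psi_1)$. The integrand of $H-J$ is supported in $K\setminus B_1$, so $|H-J|\le Cse^{-s/(2R)}$. It remains to bound $J$.

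On $\G_\epsilon$ there are $\lambda_j\ge0$ with $\lambda_1+\lambda_2=s$ and $|\omega_j-\lambda_je_n|\le\epsilon s$. With $A=se^{3\epsilon s}$,
\begin{equation}\label{eq:psi}
|\psi_j|+|\nabla\psi_j|\le CAe^{\lambda_jx_n}\quad\text{in }B_3.
\end{equation}
Replacing $(P_1,P_2,\psi_1,\psi_2)$ by $(P_2^t,P_1^t,\psi_2,\psi_1)$ only changes the sign of $J$. So we may assume $\lambda_1\ge s/2$.

The function $f=P_1(\chi\psi_1)=[P_1,\chi]\psi_1$ is supported in $B_2\setminus\overline B_1$. Using a fixed cutoff in $x_n$, split $f=f_0+f_1$, with $f_0$ supported in $\{x_n\ge-1/(4R)\}$ and $f_1$ in $\{x_n\le-1/(8R)\}$. By \eqref{eq:K}, $f_0\in C_c^\infty(U\setminus K)$. Hence
\[
w:=(G_2-G_1)f_0=0\quad\text{on }U\setminus K.
\]
Since $G_1f=\chi\psi_1$ and $G_2f=\chi\psi_1+G_2D(\chi\psi_1)$, we have
\[
w=G_2D(\chi\psi_1)+(G_1-G_2)f_1,\qquad P_2w=D(\chi\psi_1)-DG_1f_1.
\]
Let $\kappa=1/(16R)$ and $O=B_3\setminus\overline B_{1/2}$. On $K\cap O$ we have $x_n\le-1/(8R)$. So \eqref{eq:psi} gives
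\[
\|f_1\|_{L^2}\le CAe^{-\kappa s},\qquad\|w\|_{H^1(B_3)}\le CA,\qquad\|P_2w\|_{L^2(O)}\le CAe^{-\kappa s}.
\]
As $w=0$ on $O\cap\{x_n>0\}$, inequality \eqref{eq:smallness} yields $\|w\|_{L^2(B_2\setminus B_1)}\le CAe^{-\vartheta\kappa s}$. Finally,
\[
J=\int w\,[P_2^t,\chi]\psi_2+\int\chi\psi_2\,DG_1f_1.
\]
Both integrands are supported in $K$, where $|\psi_2|+|\nabla\psi_2|\le CA$. Thus $|J|\le Cs^2e^{(6\epsilon-\vartheta\kappa)s}$. It suffices to take $\epsilon$ and $c$ small compared with $\vartheta\kappa$.
\end{proof}

\subsection{A barrier and holomorphic discs}
Fix $\epsilon$ as in Lemma \ref{lem:good}. The next lemma concerns only the geometry of $\M$.

\begin{lemma}\label{lem:discs}
There are a constant $C_0$ and a continuous function $g:[-\infty,\infty)\to[1,\infty)$, smooth for $t>\log(\epsilon/2)$ and with $t\le g(t)\le C_0+\max(t,0)$, such that the following holds. Each point of $\M\setminus\G_\epsilon$ with $s\ge1$ is the center of a holomorphic disc $\{|\tau|\le1\}\to\M$ on which:
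\begin{enumerate}
\item[(i)] $s,\rho,|\zeta_1|,|\zeta_2|$ differ from their values at the center by a factor less than $2$, and $|\dot k|/s+|\dot Y|/\rho\le C_0$;
\item[(ii)] $\Delta_\tau\big(sg(\log r)\big)\le-\mu s/C_0$ and $\ell(\zeta_1,\dot\zeta_1)+\ell(\zeta_2,\dot\zeta_2)\le C_0\mu$.
\end{enumerate}
Here $\mu$ is a constant on each disc, equal to $1$ or to $1/r(0)\le1$.
\end{lemma}

\begin{proof}
It is enough to construct discs of some radius independent of the center, and then rescale $\tau$. On a holomorphic disc in $\M$ we have $\dot k\in\C e_n$, and $s,y$ are harmonic. Put $a=y\cdot\dot Y/\rho^2$ and $b=\dot k_n/s$. The chain rule gives, with $g',g''$ evaluated at $\log r$,
\begin{equation}\label{eq:levi}
\Delta_\tau\big(sg(\log r)\big)=s\Big[(g''-g')|a-b|^2+g'\Big(\frac{|\dot Y|^2}{\rho^2}-|a|^2\Big)\Big].
\end{equation}
We choose large constants $L_1,L_2,L_3$, in this order. Let $t_1=1+\log(4L_2)$ and
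\[
g(t)=t-e^{-t}-L_3^{-1}e^{-L_3(t-t_1)}+\text{const},\qquad t\ge\log(\epsilon/2).
\]
Extend $g$ as a constant to the left, and choose the additive constant so that $g\ge\max(1,t)$. For $t>\log(\epsilon/2)$ we have $g'\ge1$ and $g''<0$. Moreover,
\begin{equation}\label{eq:g}
-g''\ge\tfrac12e^{-t}g'\ \text{ for }t\ge0,\qquad -g''\ge\tfrac12L_3\,g'\ \text{ for }\log(\epsilon/2)<t\le t_1-1.
\end{equation}
The first inequality holds for every $L_3\ge1$, and the second once $e^{L_3}\ge1+2/\epsilon$.

\emph{Case 1: $|k|\ge L_1s$ at the center.} Then $|k\cdot k|\ge|k|^2-2s^2\ge|k|^2/2$. Also $s\le\rho$, so $|Y|\le3\rho$. For $d\cdot d\neq0$, let $S_dx=2(d\cdot x)d/(d\cdot d)-x$, a complex orthogonal map. For $z\in\C$ with $|z|/|k|$ below a small absolute constant, set
\[
\lambda=\Big(\frac{(k+ze_n)\cdot(k+ze_n)}{k\cdot k}\Big)^{1/2},\qquad k^*=\frac{k+ze_n}\lambda,\qquad M(z)=\lambda S_{k+k^*}S_k.
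\]
Then $M(z)$ preserves $\V$, $M(0)=I$ and $M(z)k=k+ze_n$. Since $M$ is bounded and holomorphic, $|M'(z)|\le C/|k|$ on a smaller disc.

Take $\zeta_j(\tau)=M(s(0)\tau/4)\zeta_j$ for $|\tau|\le1$. On this disc $1/5\le|b|\le1/3$, while $|a|\le|\dot Y|/\rho\le C/L_1$ and $|\dot\zeta_j|/|\zeta_j|\le C/L_1$. For large $L_1$, \eqref{eq:levi} is at most $-s/50$. So (i) and (ii) hold with $\mu=1$.

\emph{Case 2: $|k|\le L_1s$ and $r\ge L_2$ at the center.} Here $\theta=|k|/|Y|\le L_1/r(0)$ is small. We keep $k$ fixed, so that $b=0$, and put
\[
Y(\tau)=(1+\tau)Y+\lambda(\tau)\,\frac{(k\cdot k)\overline Y-(\overline Y\cdot k)k}{|Y|^2}.
\]
Then $Y(\tau)\cdot k=0$. We also have $Y(\tau)\cdot Y(\tau)=-k\cdot k$ provided that
\[
2(1+\tau)\lambda+\frac{(k\cdot k)(\overline Y\cdot\overline Y)-(\overline Y\cdot k)^2}{|Y|^4}\,\lambda^2=(1+\tau)^2-1.
\]
The coefficient of $\lambda^2$ is $O(\theta^2)$, so there is a bounded holomorphic root on $|\tau|\le1/2$ with $\lambda(0)=0$. On $|\tau|\le1/10$ we obtain (i) and
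\[
\dot Y=\frac{Y(\tau)}{1+\tau}+O(\theta^2|Y|).
\]
Since $Y(\tau)\cdot Y(\tau)=O(\theta^2|Y|^2)$, we have $|Y(\tau)|^2=(2+O(\theta^2))\rho^2$ and $y\cdot Y(\tau)=(1+O(\theta^2))\rho^2$. Hence $a=(1+\tau)^{-1}+O(\theta^2)$ and $|\dot Y|^2/\rho^2-2|a|^2=O(\theta^2)$. By \eqref{eq:g}, the expression \eqref{eq:levi} is
\[
s\big[g''|a|^2+g'O(\theta^2)\big]\le-sg'\Big(\frac1{4r}-\frac{CL_1^2}{r^2}\Big)\le-\frac s{8r}
\]
for large $L_2$. Also $\dot\zeta_j=\zeta_j/(1+\tau)+O(|k|)$. As $s\ge1$, this gives $\ell(\zeta_j,\dot\zeta_j)\le C(1+|k|)/\rho\le CL_1/r$. So (ii) holds with $\mu=1/r(0)$.

\emph{Case 3: $r\le L_2$ at the center.} By scaling, consider the compact set in $\M$ where $s=1$, $r\le L_2$ and $\dist(\omega_1,[0,e_n])\ge\epsilon$. Fix a point of it. We claim that there are $v_1,v_2\in\C^n$ with
\begin{equation}\label{eq:tangent}
v_j\cdot\zeta_j=0,\qquad v_1+v_2\in\C e_n,\qquad e_n\cdot(v_1+v_2)\ne y\cdot(v_1-v_2)/\rho^2.
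\end{equation}
Otherwise, linear algebra gives $\alpha_1,\alpha_2\in\C$ and $d\in\C^n$ with $d_n=1$ such that
\[
d-y/\rho^2=\alpha_1\zeta_1,\qquad d+y/\rho^2=\alpha_2\zeta_2.
\]
Both vectors are null, so $d\cdot y=0$. Thus $\alpha_1\zeta_1\cdot y=-1$ and $\alpha_2\zeta_2\cdot y=1$. Comparing last components gives
\[
\zeta_1\cdot e_n=-(1-y_n/\rho^2)\,\zeta_1\cdot y,\qquad\zeta_2\cdot e_n=(1+y_n/\rho^2)\,\zeta_2\cdot y.
\]
Since $\omega_{1,2}=(e_n\pm y)/2$, the real parts read $1\pm y_n+\rho^2=y_n^2/\rho^2$. Adding them gives $1+\rho^2\le1$, which is false. This proves the claim.

One of the numbers $\zeta_j\cdot e_n$ is nonzero, say the second. Let $Z=(v_1\otimes\overline\zeta_1-\overline\zeta_1\otimes v_1)/|\zeta_1|^2$. This matrix is antisymmetric and $Z\zeta_1=v_1$. Put $\zeta_1(\tau)=e^{\tau Z}\zeta_1$. Define $\zeta_2(\tau)$ by keeping the first $n-1$ components of $k$ fixed and solving $\zeta_2\cdot\zeta_2=0$ for the last component. This curve in $\M$ has tangent $(v_1,v_2)$, so $a\ne b$ at $\tau=0$. With $Z$ fixed, the curve depends continuously on its center.

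By compactness we obtain discs of a uniform radius that satisfy (i), $|\dot\zeta_j|\le C|\zeta_j|$ and $|a-b|\ge c_1>0$. The constants do not depend on $L_3$. By \eqref{eq:g}, the expression \eqref{eq:levi} is at most $sg'(C-L_3c_1^2/2)\le-s$ for large $L_3$. So (ii) holds with $\mu=1$.
\end{proof}

\subsection{The maximum principle}
We first give a one-variable lemma, based on the similarity principle of Bers and Vekua.

\begin{lemma}\label{lem:disc}
Let $f\in C^1$ and a real function $\varphi\in C^2$ on $\{|\tau|\le\varrho\}$ satisfy
\[
|f|\le e^\varphi,\qquad|\bar\p f|\le me^\varphi,\qquad\Delta\varphi\le-M,
\]
where $12m\varrho\le1$ and $M\varrho>32m$. Then $|f(0)|<e^{\varphi(0)}$.
\end{lemma}

\begin{proof}
Let $O=\{|\tau|<\varrho:|f|>e^\varphi/2\}$, and let $h$ be the Cauchy transform of $1_O\bar\p f/f$. Then $h$ is continuous, $|h|\le4m\varrho$, and $fe^{-h}$ is holomorphic in $O$. Hence
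\[
u=\log|f|-\re h-\varphi-M|\tau|^2/4
\]
is subharmonic in $O$. On $\p O$ we have $u\le4m\varrho-\min(\log2,M\varrho^2/4)<-4m\varrho$. If $|f(0)|=e^{\varphi(0)}$, then $0\in O$ and $u(0)\ge-4m\varrho$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:max}
There are $C,N$ such that $|H|\le C(1+r)^Ne^{-cs/2}$ on $\M_1$.
\end{proposition}

\begin{proof}
For $T\ge1$ and small $\beta>0$, consider on $\M^T=\M_1\cap\{r\le4e^T\}$ the barrier
\[
\varphi=C_1T-cs+\frac{c+1}T\,s^{1+\beta}g(\log r).
\]
It depends only on $\omega_1,\omega_2$. We will choose a large constant $C_2$, and then $C_1$, both independent of $T$ and $\beta$.

We claim that $S=\sup_{\M^T}|H|e^{-\varphi}\le1$. Suppose that $S>1$. By \eqref{eq:H1}, $\log|H|\le C+T+\log s$ on $\M^T$. The sets $\M^T\cap\{s\le\text{const}\}$ are compact and $\varphi$ grows superlinearly in $s$, so the supremum is attained. If $C_1$ is large in terms of $C_2$, then $|H|\le e^\varphi$ in each of the following regions:
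\begin{itemize}
\item on $\G_\epsilon$, by Lemma \ref{lem:good};
\item where $s\le C_2T$, since $\varphi\ge(C_1-cC_2)T$ there;
\item where $r\ge e^T$, since $\varphi\ge C_1T+s$ there.
\end{itemize}
So a maximum point lies outside $\G_\epsilon$ and has $s>C_2T$ and $r<e^T$.

Take the disc of Lemma \ref{lem:discs} centered at this point. By (i), it lies in $\M^T$ if $C_2\ge2/\epsilon$. On it $|H|\le H^*\le Se^\varphi$, because $\M^T$ and $\varphi$ are defined through the real parts alone. Therefore \eqref{eq:H2} and (ii) give
\[
|\bar\p_\tau H|\le C_3\mu Se^\varphi,
\]
with $C_3\ge1$ independent of $T,\beta,C_1,C_2$. By (i), (ii) and the product rule,
\[
\Delta_\tau\big(s^{1+\beta}g(\log r)\big)\le s^{1+\beta}\big(-\mu/C_0+\beta C_T\big),
\]
where $C_T$ may depend on $T$. Since $\mu\ge e^{-T}$, the bracket is at most $-\mu/(2C_0)$ when $\beta$ is small in terms of $T$. As $s$ is harmonic and $s\ge C_2T/2$, we get $\Delta_\tau\varphi\le-C_2\mu/(4C_0)$.

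Now apply Lemma \ref{lem:disc} to $H/S$, with $m=C_3\mu$ and $\varrho=1/(12C_3)$. Its hypotheses hold if $C_2>128C_0C_3/\varrho$. It contradicts $|H|=Se^\varphi$ at the center, and the claim follows.

Letting $\beta\to0$ gives
\[
\log|H|\le C_1T-cs+(c+1)sT^{-1}g(\log r)\qquad\text{on }\M^T.
\]
Given a point of $\M_1$, put $T=cs/(2C_1)$. If $T\ge1$ and $r\le e^T$, the last inequality is the assertion, because $g(\log r)\le C_0+\log(1+r)$. If $T<1$ or $r>e^T$, the assertion follows from \eqref{eq:H1} after increasing $C$ and $N$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Choose orthonormal vectors $e,e'\perp e_n$. Put $\zeta_0=e+ie'$ and
\[
\zeta_{1,2}=\tfrac12\Big(se_n\pm\big(\rho e+i\sqrt{\rho^2+s^2}\,e'\big)\Big),\qquad\rho=se^{c_2s},\quad c_2=\frac c{4N}.
\]
Then $k=se_n$ and $2\zeta_{1,2}/\rho=\pm\zeta_0+O(s/\rho)$. Proposition \ref{prop:max} gives $|H|\le Ce^{-cs/4}$ for large $s$. Let
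\[
A=\chi_0(X_1-X_2),\qquad\phi=-\tfrac12(\zeta_0\cdot\nabla)^{-1}(\zeta_0\cdot A).
\]
The first order coefficient of $\hat P_2^t$ is $-\chi_0X_2$. The phase in Lemma \ref{lem:cgo}(b) is smooth in $\zeta$ and homogeneous of degree zero. Hence $m_1m_2=e^\phi+O(e^{-c_2s/2})$ on $B_3$. Since $e^{sx_n}\le1$ on $K$,
\[
\frac{2H}\rho=\int e^{sx_n}(\zeta_0\cdot A)e^\phi\,dx+O(e^{-c_2s/2}).
\]
The factor $e^\phi$ can be removed as in Eskin--Ralston \cite{ER}. On each plane parallel to $e,e'$ we have
\[
(\zeta_0\cdot A)(e^\phi-1)=-2\zeta_0\cdot\nabla(e^\phi-1-\phi),\qquad e^\phi-1-\phi=O(|x|^{-2}).
\]
So the integral of the left side over the plane is zero, and $x_n$ is constant on the plane. Therefore, for some $c_3>0$,
\begin{equation}\label{eq:laplace}
\Big|\int e^{sx_n}\,\zeta_0\cdot A\,dx\Big|\le Ce^{-c_3s},\qquad s\ge0.
\end{equation}
The entire function $z\mapsto e^{c_3z}\int e^{zx_n}\zeta_0\cdot A\,dx$ has exponential type. It is bounded on the imaginary axis and on the positive real axis. By Phragm\'en--Lindel\"of it is bounded for $\re z\ge0$, and Paley--Wiener gives
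\[
\int\zeta_0\cdot A(x',t)\,dx'=0\qquad\text{for }t>-c_3.
\]
Decrease $c_3$ so that $K\cap\{x_n\ge-c_3\}\subset B_1$, where $\chi_0=1$. Varying $e,e'$ shows that $\int A_j(x',t)\,dx'=0$ for $j<n$ and $t>-c_3$. Differentiating in $t$, we see that every component $\p_iA_j-\p_jA_i$ has zero integral over these hyperplanes.

The constant $c_3$ is independent of $p'$. Now use the coordinates centered at $p$, and let $f$ be a component of the curl of $X_1-X_2$, cut off outside $B_2$. Varying $p'$ shows that
\[
\int f(x',t+\eta\cdot x')\,dx'=0\qquad\text{for }t>-c_3/2\text{ and small }\eta\in\R^{n-1}.
\]
We finish with the moment argument of \cite{St}. Differentiating in $\eta$ at $0$ gives $\p_t^{|\iota|}\int(x')^\iota f(x',t)\,dx'=0$ for all multi-indices $\iota$. These moments vanish for $t>0$, hence for $t>-c_3/2$. As $f$ has compact support, $f=0$ for $x_n>-c_3/2$.

If $X_1=X_2$, then $\phi=0$ and $H=\int e^{sx_n}\chi_0(V_1-V_2)\,dx+O(e^{-c_2s/2})$. So \eqref{eq:laplace} holds with $\chi_0(V_1-V_2)$ in place of $\zeta_0\cdot A$. The same argument gives $V_1=V_2$ near $p$. \qed

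\subsection{Proof of Theorem \ref{thm:linear}}
Push a small piece of $\Gamma$ outwards. This gives a smooth domain $\Omega'\supset\Omega$ for which $O_0=\Omega'\setminus\overline\Omega$ is nonempty and connected and $\p\Omega\cap\Omega'\Subset\Gamma$. By Lemma \ref{lem:jets}, $X_1$ and $X_2$ have smooth extensions that agree on $O_0$. Let $G_j$ be the Dirichlet inverse of $P_j=P_{X_j}$ on $\Omega'$.

For $f\in C_c^\infty(O_0)$, the trace of $G_1f$ on $\p\Omega$ belongs to $C_c^\infty(\Gamma)$. Replace $G_1f$ inside $\Omega$ by the solution of $P_2z=0$ with the same trace. By hypothesis the normal derivative does not jump, so the resulting function is $G_2f$. Thus the pairs match on $O_0$.

Let $O$ be the component of the interior of $\{X_1=X_2\}$ that contains $O_0$. For $f\in C_c^\infty(O_0)$, unique continuation gives $(G_1-G_2)f=0$ in $O$. So for $f'\in C_c^\infty(O)$, the function $(G_1^t-G_2^t)f'$ vanishes on $O_0$. It solves a homogeneous equation in $O$, so it vanishes on $O$. The pairs therefore match on $O$.

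Suppose that $O\ne\Omega'$. Then there are an open ball $B\subset O$ and a point $p\in\p B\cap\p O\cap\Omega'$. Normalize $B$ to be the unit ball, and let $\mathcal Ku(x)=|x|^{2-n}u(x/|x|^2)$. Near $p$, the operators $P_j^\sharp=|x|^{-4}\mathcal KP_j\mathcal K$ have the form $\Delta+X_j^\sharp\cdot\nabla+V_j^\sharp$. They have Green operators $G_j^\sharp=\mathcal KG_j\mathcal K|x|^4$, and these pairs match outside $\overline B$.

By Proposition \ref{prop:local}, $X_1^\sharp-X_2^\sharp=2\nabla\phi$ in a small ball about $p$, and we may take $\phi=0$ outside $\overline B$. The pair $(e^{-\phi}P_2^\sharp e^\phi,e^{-\phi}G_2^\sharp e^\phi)$ still matches $(P_1^\sharp,G_1^\sharp)$ there, and the first order coefficients now agree. The second part of the proposition gives $P_1^\sharp=e^{-\phi}P_2^\sharp e^\phi$ near $p$.

Transforming back, $P_1=e^{-\phi_0}P_2e^{\phi_0}$ near $p$, with $\phi_0=0$ in $B$. Since $P_j1=0$, we get $P_2(e^{\phi_0}-1)=0$. Unique continuation gives $\phi_0=0$. Hence $X_1=X_2$ near $p$, contradicting $p\in\p O$. \qed

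\section{Recovering the gauge}

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
Suppose that the data agree. By Lemma \ref{lem:bdry} and Theorem \ref{thm:linear},
\begin{equation}\label{eq:X}
X_f=\wt X_f\quad\text{in }\Omega\text{ for all }f\in\N_\delta.
\end{equation}
Let $c$ be the value of $\tilde\gamma/\gamma$ over a component $\Gamma_0$ of $\Gamma$. For nonzero $h\ge0$ supported in $\Gamma_0$, \eqref{eq:w} and \eqref{eq:X} give $\tilde w=cw$. On $\Gamma\setminus\Gamma_0$ this implies $\tilde a_f\p_\nu\tilde v=ca_f\p_\nu v$. There $\p_\nu\tilde v=\p_\nu v\neq0$, by Lemma \ref{lem:open} and Hopf's lemma. So $\tilde a_f=ca_f$ on all of $\Gamma$. Consequently $\tilde w=cw$ for every $h\in C_c^\infty(\Gamma)$.

Define $\Phi$, with values near $\tilde u_0(x)$, on a strip around the graph of $u_0$ by
\begin{equation}\label{eq:Phi}
\int_{\tilde u_0(x)}^{\Phi(x,t)}\tilde\gamma(x,t')\,dt'=c\int_{u_0(x)}^t\gamma(x,t')\,dt'.
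\end{equation}
It is smooth up to $\p\Omega$ and satisfies the first identity in \eqref{eq:g2}. Decrease $\delta$ so that $\U_\delta$ lies in the strip. The equality $\tilde w=cw$ says that
\[
\tilde\gamma(x,\tilde u_{\epsilon f})\,\p_\epsilon\tilde u_{\epsilon f}=c\gamma(x,u_{\epsilon f})\,\p_\epsilon u_{\epsilon f}.
\]
Integrating over $0\le\epsilon\le1$ gives $\tilde u_f=\Phi(x,u_f)$. Now \eqref{eq:X} becomes
\begin{equation}\label{eq:XX}
(\nabla_x\log\tilde\gamma)(x,\Phi(x,t))=\nabla_x\log\gamma(x,t)\quad\text{on }\U_\delta.
\end{equation}
On this set,
\[
\p_t\big[\tilde\gamma(x,\Phi)\nabla_x\Phi\big]=\nabla_x\big[\tilde\gamma(x,\Phi)\p_t\Phi\big]-(\nabla_x\tilde\gamma)(x,\Phi)\,\p_t\Phi=c\nabla_x\gamma-c\nabla_x\gamma=0.
\]
The fibers of $\U_\delta$ are intervals, so the bracket on the left equals its value at $t=u_0(x)$. That value is
\[
E=\tilde\gamma(x,\tilde u_0)\nabla\tilde u_0-c\gamma(x,u_0)\nabla u_0.
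\]
This proves \eqref{eq:g2}, and taking the divergence of $E$ proves \eqref{eq:g1}. On $\Gamma$ we have $\tilde u_f=u_f$ and $\nabla\tilde u_0=\nabla u_0$, which gives \eqref{eq:g3}.

Conversely, assume \eqref{eq:g1}--\eqref{eq:g3} and put $\tilde u=\Phi(x,u_f)$. Then
\[
\tilde\gamma(x,\tilde u)\nabla\tilde u=c\gamma(x,u_f)\nabla u_f+E,
\]
so $\tilde u$ solves the second equation. Its boundary value is $\tilde u_0+f$. For small $f$ it is close to $\tilde u_0$ in $C^{2,\alpha}$, so $\tilde u=\tilde u_f$. Over $\Gamma$ we have $\p_t\Phi=1$ and $\nabla_x\Phi=0$. Hence the data agree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:break}]
Regard $E$ as a one-form. Applying $d_x$ to $\tilde\gamma(x,\Phi)d_x\Phi=E$ and using \eqref{eq:XX} gives $dE=d_x\log\gamma\wedge E$ on $\U_\delta$. Differentiating in $t$, we get $d_x\p_t^j\log\gamma\wedge E=0$ for all $j\ge1$. So $E$ vanishes on a dense set, hence everywhere. Thus $\wt F=cF$, and $\nabla_x\Phi=0$ on $\U_\delta$.

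In the analytic case $\Phi$ is analytic in $t$, by \eqref{eq:Phi}. The set of $x\in\Omega\cup\Gamma$ for which $\Phi(x,\cdot)$ is the identity is closed and contains $\Gamma$. It is also open, because $\Phi$ is independent of $x$ near each point $(x,u_0(x))$. Hence $\Phi=t$, and \eqref{eq:g2} gives $\tilde\gamma=c\gamma$.
\end{proof}

\section{Concluding the proof}

It remains to prove Theorem \ref{thm:affine}. Apply Theorem \ref{thm:gauge} and rescale so that $c=1$. On $\U_\delta$ put
\[
a=\sigma+qt,\qquad\tilde a=\tilde\sigma+\tilde q\Phi,\qquad N=q\tilde a^2-\tilde qa^2.
\]
From $\p_t\Phi=a/\tilde a$ we find $\p_tN=0$ and $\p_t(a/\tilde a)=N/\tilde a^3$. Identity \eqref{eq:XX} reads
\begin{equation}\label{eq:Xaff}
\frac{\nabla\sigma+t\nabla q}a=\frac{\nabla\tilde\sigma+\Phi\nabla\tilde q}{\tilde a}.
\end{equation}
Its $t$-derivative gives $W=\wt W(a/\tilde a)^3$, where $\wt W=\tilde\sigma\nabla\tilde q-\tilde q\nabla\tilde\sigma$. If $N(x)\ne0$, then $a/\tilde a$ is not constant in $t$, so $W(x)=0$. Also $N=0$ on $\Gamma$, by \eqref{eq:g3}. Thus $N=0$ on the relatively closed set
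\[
S=\Gamma\cup(\Omega\cap\supp W)\subset\Omega\cup\Gamma.
\]
Define smooth functions $\lambda=\p_t\Phi(x,u_0)>0$ and $\phi=\tilde u_0-\lambda u_0$. Over $S$ we have $\Phi=\lambda t+\phi$ and $\tilde a=a/\lambda$. Hence
\begin{equation}\label{eq:S}
\tilde q=q/\lambda^2,\qquad\tilde\sigma+\tilde q\phi=\sigma/\lambda\qquad\text{on }S.
\end{equation}
On $\Gamma$ we have $\lambda=1$ and $\phi=0$.

\emph{The support of $W$.} On the open set $\{W\ne0\}$, the field
\[
E=\lambda^{-1}(\sigma+qt)(t\nabla\lambda+\nabla\phi)
\]
is independent of $t$. So $q\nabla\lambda=0$ and $\sigma\nabla\lambda+q\nabla\phi=0$. Since $q\ne0$ on a dense subset of $\{W\ne0\}$, we get $\nabla\lambda=\nabla\phi=E=0$ there. By continuity, $\nabla\lambda=\nabla\phi=0$ and $\wt F=F$ on $S\cap\Omega$.

\emph{The complement.} Let $\Omega_i$ be a component of $\Omega\setminus S$. There $W=0$, so both sides of \eqref{eq:Xaff} equal a vector field $X(x)$ that does not depend on $t$. Each of $\sigma,q,\tilde\sigma,\tilde q$ then satisfies $\nabla h=hX$. So the nonvanishing vector $(\sigma,q,\tilde\sigma,\tilde q)$ has constant direction on $\overline\Omega_i$.

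The set $S_i=\p\Omega_i\cap(\Omega\cup\Gamma)$ is nonempty and contained in $S$. If $q\ne0$ on $\Omega_i$, then \eqref{eq:S} shows that $\lambda$ and $\phi$ are constant on $S_i$. Otherwise $q=\tilde q=0$ on $\overline\Omega_i$, and $\lambda=\sigma/\tilde\sigma$ is still constant on $S_i$.

\emph{Continuation from $\Gamma$.} Join a point of $\Gamma$ to a given point of $S\cap\Omega$ by a smooth path in $\Omega$. The derivative of $\lambda$ along the path vanishes at the interior points that lie in $S$. The remaining parameters form open intervals. Each is mapped into one $\Omega_i$, so $\lambda$ takes equal values at its two ends. Integrating along the path gives $\lambda=1$ on $S$. By \eqref{eq:S}, $\tilde q=q$ on $S$. Constancy of direction extends this to each $\Omega_i$, which proves (a).

If $\{q\ne0\}$ is dense, then $q\ne0$ on every $\Omega_i$, and the same argument gives $\phi=0$ on $S$. Then $\tilde\sigma=\sigma$ on $S$ and on each $\Omega_i$, which proves (b). Part (c) follows, since $q$ cannot vanish on an open subset of $\{W\ne0\}$.

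Finally, let $W=0$ on a ball $B\Subset\Omega$. Then $(\sigma,q)$ has constant direction on $B$, so $\gamma=\theta(x)\gamma_0(t)$ there, with $\theta>0$ and $\gamma_0$ affine. For a small nonzero $\psi\in C_c^\infty(B)$, define $\Phi$ by
\[
\int_t^{\Phi(x,t)}\gamma_0(t')\,dt'=\psi(x)\quad\text{over }B,\qquad\Phi=t\quad\text{elsewhere}.
\]
Then \eqref{eq:g2} and \eqref{eq:g3} hold with $\tilde\gamma=\gamma$, $c=1$ and $E=\theta\nabla\psi$. By Theorem \ref{thm:gauge}, the triple
\[
\big(\gamma,\ F+\nabla\cdot(\theta\nabla\psi),\ \Phi(x,u_0)\big)
\]
has the same data. Its source differs from $F$, because $\int\psi\,\nabla\cdot(\theta\nabla\psi)<0$. \qed

\section*{Appendix A: Proof of Lemma \ref{lem:cgo}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Write $\zeta=\omega+i\eta$ and
\[
p_\zeta(\xi)=-(\zeta+i\xi)\cdot(\zeta+i\xi)=|\xi+\eta|^2-|\omega|^2-2i\omega\cdot\xi.
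\]
Its zero set $\Sigma_\zeta$ is an $(n-2)$-sphere of radius $|\omega|$. On $\Sigma_\zeta$, the gradients of $\re p_\zeta$ and $\operatorname{Im}p_\zeta$ are orthogonal and have length $2|\omega|$. By homogeneity, $|p_\zeta|\ge C^{-1}(|\xi|+|\zeta|)\dist(\xi,\Sigma_\zeta)$. Since $\Sigma_\zeta$ has codimension two,
\begin{equation}\label{eq:A1}
\int_{|\xi-\xi_0|<1}\Big(\frac{|\xi|+|\zeta|}{|p_\zeta(\xi)|}\Big)^b\,d\xi\le C_b,\qquad0<b<2,
\end{equation}
uniformly in $\xi_0\in\R^n$ and $|\zeta|>1/2$.

\emph{Existence and (a).} Let $\mathcal A$ be the Banach space of functions whose Fourier transform is a measure with $\|u\|=\int\langle\xi\rangle^{n+2}\,d|\hat u|<\infty$. Let $G_\zeta$ be the Fourier multiplier $1/p_\zeta$, and put $Q_\zeta=X\cdot(\nabla+\zeta)+V$. If $X$ and $V$ have $C^{2n+4}$ norm at most $\epsilon_0$, then
\begin{equation}\label{eq:A2}
|\widehat{Q_\zeta u}(\xi)|\le C\epsilon_0(|\xi|+|\zeta|)\int\langle\xi-\xi'\rangle^{-2n-3}\,d|\hat u|(\xi').
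\end{equation}
By \eqref{eq:A1}, $\|G_\zeta Q_\zeta\|_{\mathcal A\to\mathcal A}\le1/2$ for small $\epsilon_0$. So the equation
\[
m=1+G_\zeta Q_\zeta m
\]
has a unique solution in $\mathcal A$, and it is bounded uniformly in $\zeta$. The function $e^{\zeta\cdot x}m$ solves the differential equation, and (a) holds. By \eqref{eq:A2}, $h=Q_\zeta m$ satisfies $|\hat h(\xi)|\le C|\zeta|\langle\xi\rangle^{-n-1}$.

Near any $\zeta_*\in\V$ we can write $\zeta=\lambda O\zeta_*$, with $\lambda>0$ and $O\in SO(n)$ depending smoothly on $\zeta$. Substituting $Ox/\lambda$ for $x$ turns the integral equation into the one for $\zeta_*$, with coefficients depending smoothly on $(\lambda,O)$. Together with interior elliptic regularity, this shows that $m$ is smooth in $(x,\zeta)$. The same substitution shows that $1/p_\zeta$ is smooth in $\zeta$ as a tempered distribution.

\emph{Proof of (b).} Let $G_\zeta^0=-\frac12(\zeta\cdot\nabla)^{-1}$, which is the multiplier $1/p^0$ with $p^0=-2i\zeta\cdot\xi$. Put $a=\exp(G_\zeta^0(\zeta\cdot X))$. Its derivatives are bounded on $B_3$, uniformly in $\zeta$. Liouville's theorem on each plane gives $a=1+G_\zeta^0((\zeta\cdot X)a)$. Hence $a\in\mathcal A$ and
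\[
(I-G_\zeta Q_\zeta)(m-a)=(G_\zeta-G_\zeta^0)\big((\zeta\cdot X)a\big)+G_\zeta(X\cdot\nabla a+Va).
\]
By \eqref{eq:A1}, the last term is $O(|\zeta|^{-1})$ in $\mathcal A$. The quantity $|1/p_\zeta-1/p^0|$ equals $|\xi|^2/|p_\zeta p^0|$, and it is at most $1/|p_\zeta|+1/|p^0|$. Taking the geometric mean gives
\[
|1/p_\zeta-1/p^0|\le C|\xi|\big(|p_\zeta|^{-3/2}+|p^0|^{-3/2}\big).
\]
The integral of $|p_\zeta|^{-3/2}+|p^0|^{-3/2}$ over any unit ball is $O(|\zeta|^{-3/2})$. So the first term is $O(|\zeta|^{-1/2})$ in $\mathcal A$, and (b) follows.

\emph{Proof of (c).} Along the curve, $p=p_{\zeta(\tau)}(\xi)$ is holomorphic in $\tau$, and
\[
\bar\p_\tau\frac{\bar p}{|p|^2+\epsilon^2}=\overline{\p_\tau p}\,\frac{\epsilon^2}{(|p|^2+\epsilon^2)^2}.
\]
Letting $\epsilon\to0$ gives $\bar\p_\tau(1/p)=\pi\overline{\p_\tau p}\,dS/(4|\omega|^2)$, where $dS$ is surface measure on $\Sigma_\zeta$. Since $Q_\zeta$ is holomorphic in $\zeta$,
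\[
\bar\p_\tau m=G_\zeta Q_\zeta\bar\p_\tau m+\int e^{ix\cdot\xi}\,d\mu_\tau(\xi),\qquad
d\mu_\tau=\frac{i\pi\,\overline{\dot\zeta}\cdot\xi}{(2\pi)^n|\zeta|^2}\,\hat h(\xi)\,dS.
\]
In particular $\bar\p_\tau m\in\mathcal A$. For $\xi\in\Sigma_\zeta$ we have $p_\zeta(\xi+\xi')=p_{\zeta+i\xi}(\xi')$. So $e^{ix\cdot\xi}m(x,\zeta+i\xi)$ is the solution in $\mathcal A$ of $u=e^{ix\cdot\xi}+G_\zeta Q_\zeta u$. Uniqueness gives the formula in (c).

Finally, $|\overline\zeta\cdot\xi|=|\xi|^2/2$ on $\Sigma_\zeta$. For every $\lambda\in\C$ we therefore have $|\overline{\dot\zeta}\cdot\xi|\le(|\lambda|+|\dot\zeta-\lambda\zeta|)\langle\xi\rangle^2$ there. It follows that
\[
\|\mu_\tau\|\le C\ell(\zeta,\dot\zeta)\int_{\Sigma_\zeta}\langle\xi\rangle^{1-n}\,dS\le C\ell(\zeta,\dot\zeta).
\]
This completes the proof. \qed

\end{document}
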